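\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Bochner--Riesz means on the Grushin plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all pairs $(p,\delta)$ for which the Bochner--Riesz means of order $\delta$ of the Grushin operator $-\partial_x^2-x^2\partial_y^2$ are bounded on $L^p(\R^2)$. The critical index was known for $p=1,2,\infty$. We show that it equals $\max\{\frac43|\frac1p-\frac12|-\frac16,0\}$ for every $p$, so it is in general larger than the Euclidean index. When this number is positive and $1<p<\infty$, the means are bounded even at the critical index. The endpoint bound rests on an unbalanced improvement between dyadic layers around the line $x=0$, modelled on the one found by Jeong, Lee, and Ryu for the Hermite spectral projection.
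\end{abstract}

\maketitle

\section{Introduction}

Let $L=-\partial_x^2-x^2\partial_y^2$ be the Grushin operator on $\R^2$. The Fourier transform in $y$ turns $L$ into the family of Hermite operators $-\partial_x^2+\eta^2x^2$. Thus, if $h_m$ is the $m$-th normalized Hermite function, we have $F(\sqrt L)f(x,\cdot)=\int K_F(x,x',D_y)f(x',\cdot)\,dx'$, where
\begin{equation}\label{symbol}
K_F(x,x',\eta)=\sum_{m\ge0}F\big(\sqrt{(2m+1)|\eta|}\big)\,|\eta|^{\frac12}h_m(|\eta|^{\frac12}x)\,h_m(|\eta|^{\frac12}x').
\end{equation}
This paper concerns the Bochner--Riesz means $(1-L/t)_+^\delta$, $\delta\ge0$. Since $L$ is homogeneous under $(x,y)\mapsto(rx,r^2y)$, their $L^p$ norms do not depend on $t>0$. We therefore consider only
\[
S^\delta=(1-L)_+^\delta .
\]

For the Laplacian on $\R^2$ the corresponding problem was solved by Carleson and Sj\"olin \cite{CS}, and the critical index is $\max\{2|\frac1p-\frac12|-\frac12,0\}$. The transplantation theorem of Kenig, Stanton, and Tomas \cite{KST}, applied at a point where $L$ is elliptic, shows that boundedness of $S^\delta$ on $L^p$ implies that of the Euclidean means of order $\delta$. In particular, $\delta>0$ is necessary if $p\ne2$ \cite{Fe}, and $\delta>1/2$ is necessary if $p=1,\infty$.

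Martini and Sikora \cite{MS} proved that $S^\delta$ is bounded on $L^p$ for all $1\le p\le\infty$ when $\delta>1/2$. Martini and M\"uller \cite{MM} obtained the analogous sharp result for the Grushin operators on $\R^{d_1}\times\R^{d_2}$ in all dimensions. Results depending on $p$ are due to Chen and Ouhabaz \cite{CO} and Niedorf \cite{Ni}, who reached the Euclidean index for
\[
1\le p\le\min\Big\{\frac{2d_1}{d_1+2},\frac{2(d_2+1)}{d_2+3}\Big\}.
\]
See also \cite{MNSS} for recent work on the Heisenberg group. This range is empty when $d_1=d_2=1$. To our knowledge, the best sufficient condition in the plane has been $\delta>|\frac1p-\frac12|$, which follows from \cite{MS} by interpolation, and the critical index has not been known for any $p\ne1,2,\infty$.

\subsection*{The critical index}
Let us set
\[
\delta(p)=\max\Big\{\frac43\Big|\frac1p-\frac12\Big|-\frac16,\ 0\Big\}.
\]
So $\delta(p)=\frac12-\frac4{3p}$ for $p\ge8/3$. Our main result is a complete answer in the plane.

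\begin{thm}\label{main}
Let $1\le p\le\infty$, $p\neq2$, and $\delta\ge0$. Then $S^\delta$ is bounded on $L^p(\R^2)$ if and only if one of the following holds:
\begin{enumerate}
\item[$(i)$] $8/5\le p\le8/3$ and $\delta>0$;
\item[$(ii)$] $p\in(1,8/5)\cup(8/3,\infty)$ and $\delta\ge\delta(p)$;
\item[$(iii)$] $p\in\{1,\infty\}$ and $\delta>1/2$.
\end{enumerate}
\end{thm}

Case $(iii)$ and the necessity in $(i)$ are the known results recalled above. The rest is new. For every $p$ in $(ii)$, $\delta(p)$ exceeds the Euclidean index. An obstruction of a similar kind was found by Lee and Ryu \cite{LR} for Hermite expansions. The value $\delta=\delta(p)$ is allowed in $(ii)$, whereas the Euclidean means are never bounded at their critical index when $p\ne2$.

\subsection*{Unbalanced improvement}
Let $\chi$ be a Schwartz function such that $\widehat\chi$ is supported in $\{1/2\le|\tau|\le2\}$. For a large dyadic number $R$ we set
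\[
T_R=\chi\big(R(\sqrt L-1)\big)+\chi\big(-R(\sqrt L+1)\big).
\]
Up to a harmless term, $S^\delta$ is a sum of operators $R^{-\delta}T_R$. We shall see that these can all have norm about $1$ when $\delta=\delta(p)>0$, so the triangle inequality does not give the endpoint.

The same difficulty arises in the endpoint estimate for the Hermite spectral projection. Jeong, Lee, and Ryu \cite{JLR} overcame it by localizing the input and the output to two different dyadic layers around the turning sphere. They showed that the natural bound improves by a power of the ratio of the two scales, and then summed without loss. We follow this idea, with layers around the line $x=0$. Let $\one_a$ be the indicator of $\{a/2<|x|\le a\}$ for dyadic $a\ge2$, and let $\one_1$ be the indicator of $\{|x|\le1\}$.

\begin{thm}\label{unbalanced}
Let $C_1\ge1$, and let $a,b\in[1,C_1R]$ be dyadic numbers. If $8/3<p<\infty$, there is $c=c(p)>0$ such that
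\begin{equation}\label{unb}
\|\one_aT_R\one_b\|_{p\to p}\lesssim R^{\delta(p)}\Big(\frac bR\Big)^{c}\min\Big(\frac{a^3}{R^2},\frac{R^2}{a^3}\Big)^{c}.
\end{equation}
If $p=8/3$, the left side is $O(R^\epsilon)$ for every $\epsilon>0$. The bounds are uniform for $\chi$ in bounded subsets of the Schwartz class.
\end{thm}

Unlike in \cite{JLR}, the balanced position is not $a\sim b$ but $a\sim b^{2/3}$. The reason is that a wave coming from $|x|\sim R$ can be focused on a rectangle of size $R^{2/3}\times R$ along the line $x=0$.

\subsection*{Our approach}
We apply Poisson summation to \eqref{symbol}. For $|\eta|\sim1/k$ this expresses $T_R$ as an average of about $R/k$ oscillatory multipliers in $y$, one for each number of oscillations that a ray makes across the line $x=0$. Individually these multipliers are too large on $L^4$. We show that they are small on average, with a loss that depends on the distance from the output to the line. This uses the classical $L^4$ method \cite{CS,Ho} in its bilinear form \cite{TVV}, together with a spatial localization as in \cite{RS}. Interpolation with simple $L^2$ and $L^\infty$ bounds then gives \eqref{unb}.

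\subsubsection*{Organization}
In Section \ref{sec:suff} we deduce the sufficiency part of Theorem \ref{main} from Theorem \ref{unbalanced}. Section \ref{sec:rep} contains the representation of $T_R$. In Section \ref{sec:unb} we prove Theorem \ref{unbalanced} assuming the $L^4$ estimate, Proposition \ref{L4}, which is proved in Section \ref{sec:L4}. Section \ref{sec:sharp} shows that $\delta(p)$ cannot be lowered.

\subsubsection*{Notations}
Implicit constants may depend on $p$, $\delta$, $\epsilon$, and the order of differentiation, but not on any of the scales. The letter $c$ denotes small positive constants, and $M$ an integer which can be taken as large as we wish. We write $D=-i\partial$ and $\widehat\chi(\tau)=\int\chi(u)e^{-iu\tau}du$.

\section{Dyadic decomposition: Proof of the sufficiency}\label{sec:suff}

By duality and the results recalled above, we may assume $2<p<\infty$ and $\delta>0$.

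Write $(1-s^2)_+^\delta=F_1(s-1)+F_1(-s-1)$, where $F_1$ is compactly supported and singular only at $0$. Then $\widehat F_1$ is a symbol of order $-1-\delta$. Decomposing $\widehat F_1$ dyadically, we get
\begin{equation}\label{dyadic}
S^\delta=m_0(\sqrt L)+\sum_{R\ge R_0}R^{-\delta}T_R .
\end{equation}
Here $R_0$ is a large constant, $m_0$ is an even Schwartz function, and $T_R$ is defined by a function $\chi=\chi_R$ which stays in a bounded subset of the Schwartz class. The series converges in the operator norm of $L^2$, and $m_0(\sqrt L)$ is bounded on $L^p$ by the multiplier theorem of \cite{MS}.

The operator $T_R$ is a superposition of $\cos(\tau\sqrt L)$ with $|\tau|\le2R$. The wave equation for $L$ propagates with unit speed in the control distance \cite{Me}, that is, along curves with $|\dot x|\le1$ and $|\dot y|\le|x|$. So the kernel of $T_R$ is supported in
\begin{equation}\label{speed}
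|x-x'|\le2R,\qquad|y-y'|\le2R(|x'|+2R).
\end{equation}

\subsection{Estimate away from the line $x=0$}
In this region we only need the classical theory.

\begin{lem}\label{far}
If $C_0$ is a large dyadic constant, then for $2\le p<\infty$ and $\epsilon>0$,
\[
\|T_R\one_{\{|x|>C_0R\}}\|_{p\to p}\lesssim R^{\max(\frac12-\frac2p,\,0)+\epsilon}.
\]
\end{lem}

\begin{proof}
By \eqref{speed} it suffices to consider functions supported in a rectangle $|x-x_0|\le R$, $|y-y_0|\le R|x_0|$ with $|x_0|\ge C_0R$. Put $x=x_0+RX$ and $y=y_0+Rx_0Y$. Then $R^2L$ becomes $-\partial_X^2-(1+\varkappa X)^2\partial_Y^2$, where $|\varkappa|=R/|x_0|\le1/C_0$. On a fixed ball this is a small smooth perturbation of $-\Delta$. Let $d$ be the associated Riemannian distance.

We use two standard facts, both uniform in $\varkappa$. First, by the short-time wave parametrix, the kernel of $T_R$ in the new variables is $R^{1/2}\sum_\pm e^{\pm iRd}\alpha_\pm+O(R^{-1})$, with amplitudes bounded in $C^\infty$ and supported where $d\sim1$ \cite[\S5.1]{So}. Second, by the Carleson--Sj\"olin theorem, an operator with kernel $e^{\pm iRd}\alpha_\pm$ has norm $O(R^{-1/2+\epsilon})$ on $L^4$ (\cite{Ho}, \cite[\S2.2]{So}). Hence the norms on $L^2$, $L^4$, and $L^\infty$ are $O(1)$, $O(R^\epsilon)$, and $O(R^{1/2})$. Interpolation finishes the proof.
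\end{proof}

\subsection{Summation over the layers}
We apply Theorem \ref{unbalanced} with $C_1=2C_0$. By \eqref{speed},
\[
T_R\one_{\{|x|\le C_0R\}}=\sum_{a\le C_1R}\ \sum_{b\le C_0R}\one_aT_R\one_b .
\]
There are $O(\log^2R)$ terms. With Lemma \ref{far} this gives $\|T_R\|_{8/3\to8/3}\lesssim R^\epsilon$. Interpolating with the $L^2$ bound and summing in \eqref{dyadic}, we obtain the sufficiency in $(i)$.

Now let $8/3<p<\infty$ and $\delta\ge\delta(p)$. Since $\max(\frac12-\frac2p,0)<\delta(p)$, the contributions in Lemma \ref{far} are summable. For $b\le C_0R$ we have
\[
\min\Big(\frac{a^3}{R^2},\frac{R^2}{a^3}\Big)\lesssim\Big(\frac Rb\Big)^2\min\Big(\frac{a^3}{b^2},\frac{b^2}{a^3}\Big).
\]
We use this in \eqref{unb}, after lowering the exponent of the minimum to $c/4$, and get
\[
\sum_{R\ge b/C_0}R^{-\delta}\|\one_aT_R\one_b\|_{p\to p}\lesssim\min\Big(\frac{a^3}{b^2},\frac{b^2}{a^3}\Big)^{c/4}.
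\]
The right side has bounded sums in $a$ and in $b$, so it defines a bounded matrix on $\ell^p$. As the layers are disjoint, $\sum_RR^{-\delta}T_R\one_{\{|x|\le C_0R\}}$ is bounded on $L^p$. This proves the sufficiency in $(ii)$.\qed

\section{Representation of the operator $T_R$}\label{sec:rep}

\subsection{Hermite functions}
Let $\Theta(t)=\int_t^1\sqrt{1-v^2}\,dv$ for $0\le t\le1$. Let $\zeta$ be the smooth function on $[0,2]$ in the Airy expansion of $h_m$. It satisfies $\zeta'>0$, $\zeta(1)=0$, and $\frac23(-\zeta)^{3/2}=\Theta$ on $[0,1]$. We recall Olver's theorem (\cite{Ol}, \cite[\S12.10(vii)]{DL}), combined with Stirling's formula. For every $M$ there are finitely many smooth functions $A_l,B_l$ such that, with $\lambda=2m+1$ and $0\le t\le2$,
\[
h_m(\lambda^{\frac12}t)=\lambda^{-\frac1{12}}\sum_{l\ge0}\lambda^{-l}\Big(A_l(t)\operatorname{Ai}(\lambda^{\frac23}\zeta(t))+\lambda^{-\frac13}B_l(t)\operatorname{Ai}'(\lambda^{\frac23}\zeta(t))\Big)+O(\lambda^{-M}).
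\]
Moreover, $h_m(\lambda^{1/2}t)=O(e^{-c\lambda})$ for $t\ge3/2$. The finite sum makes sense for real $\lambda$.

\begin{lem}\label{hermite}
For large $k$ there is a function $W(t,\lambda)$, defined for $t\ge0$ and real $\lambda\in[k/4,4k]$, such that $h_m(\lambda^{1/2}t)=\lambda^{-1/4}W(t,\lambda)+O(k^{-M})$ when $\lambda=2m+1$. It is a sum of terms
\[
\nu^{-\frac14}\alpha(t,\lambda)e^{i\kappa\lambda\Theta(t)},\qquad|\partial_t^l(\lambda\partial_\lambda)^{l'}\alpha|\lesssim\nu^{-l},
\]
of the following three kinds.
\begin{enumerate}
\item[$(C)$] Two central terms with $\nu=1$ and $\kappa=\pm1$. Their amplitudes $\alpha_\kappa$ vanish for $t\ge1/2$. They are polynomials in $1/\lambda$ whose coefficients are smooth in $t$ and independent of $k$.
\item[$(O)$] For each dyadic $\nu$ with $k^{-2/3}\lesssim\nu\le1$, two terms with $\kappa=\pm1$, supported where $t\ge1/4$ and $1-t\sim\nu$.
\item[$(A)$] A sequence of terms with $\nu=k^{-2/3}$ and $\kappa=0$, each supported in a $t$-interval of length $O(\nu)$ inside $[1/2,2]$. The $n$-th of them carries an extra factor $O(n^{-2})$.
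\end{enumerate}
For $t\le1/4$ we have $\alpha_{\pm1}=(2\pi)^{-1/2}e^{\mp i\pi/4}(1-t^2)^{-1/4}+O(1/\lambda)$.
\end{lem}

\begin{proof}
For $z\ge1$ we have $\operatorname{Ai}(-z)=z^{-1/4}\sum_\pm a_\pm(z)e^{\pm\frac23iz^{3/2}}$, where $a_\pm$ are symbols of order zero with expansions in powers of $z^{-3/2}$. The same holds for $\operatorname{Ai}'$ with $z^{1/4}$ in place of $z^{-1/4}$. A partition of unity, dyadic in $1-t$, gives the terms $(O)$. It also gives the terms $(C)$ once the expansions are truncated. The remaining region $t\ge1-Ck^{-2/3}$ is cut into intervals of length $k^{-2/3}$, and the rapid decay of $\operatorname{Ai}$ on the positive axis gives $(A)$. The last assertion is the usual leading asymptotics of $h_m$.
\end{proof}

\subsection{Poisson summation}
Fix $\psi\in C_c^\infty((0.9,1.1))$ which equals $1$ near $1$, and set
\[
F(s)=\psi(s)\chi(R(s-1)).
\]
In this subsection we only assume that $\widehat\chi$ is supported in $[-2,2]$. For $\eta>0$ we write
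\begin{equation}\label{vars}
\lambda=\frac{s^2}\eta,\quad t=\frac{\eta|x|}s,\quad t'=\frac{\eta|x'|}s,\quad S_s(x,\eta)=\int_0^{|x|}\sqrt{s^2-\eta^2v^2}\,dv .
\end{equation}
Note that $\lambda\Theta(t)=\pi\lambda/4-S_s(x,\eta)$.

\begin{lem}\label{rep}
Let $\epsilon_0>0$, let $C_2\gg C_1$ be a dyadic constant, and let $|x|,|x'|\le C_1R$.

$(a)$ Let $R^{\epsilon_0}\le k\le C_2R$ and $1/(2k)\le\eta\le2/k$. There is an integer $N\sim R/k$ such that
\begin{equation}\label{poisson}
K_F(x,x',\eta)=\sum_{|j|\le N}e^{-i\pi j}\int F(s)W(t,\lambda)W(t',\lambda)e^{i\pi j\lambda}ds+O(R^{-20}).
\end{equation}
Here $j\in\Z$ if $xx'>0$, and $j\in\Z+\frac12$ if $xx'<0$.

$(b)$ Let $0<\eta\le2/(C_2R)$. Then
\[
K_F(x,x',\eta)=\sum_{\kappa=\pm1}c_\kappa\int F(s)\alpha_\kappa(t,\lambda)\alpha_{\kappa'}(t',\lambda)e^{-i\kappa S_s(x,\eta)-i\kappa'S_s(x',\eta)}ds+O(R^{-20}),
\]
where $\kappa'=-\kappa\operatorname{sgn}(xx')$. The constants $c_\kappa$ equal $1$ if $xx'>0$, and $\pm i$ if $xx'<0$.
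\end{lem}

\begin{proof}
Insert Lemma \ref{hermite} into \eqref{symbol}. The error is acceptable because $\lambda\gtrsim R^{\epsilon_0}$. With $\lambda=2m+1$ and $s=\sqrt{\lambda\eta}$, the $m$-th term is $F(s)(\eta/s)W(t,\lambda)W(t',\lambda)$, multiplied by $(-1)^m$ if $xx'<0$. We apply Poisson summation in $m$ and use $dm=s\,ds/\eta$. This gives the sum in \eqref{poisson}, taken over all $j$.

Next we write $\chi(R(s-1))=(2\pi)^{-1}\int\widehat\chi(\tau)e^{iR\tau(s-1)}d\tau$ and expand each $W$. In case $(a)$, the $s$-derivative of the total phase is $2\pi js/\eta+O(R+k)$. It has size $|j|k$ if $|j|>N$, where $N$ is a large multiple of $1+R/k$. Each further derivative of the phase, and each derivative of the amplitude, costs at most $Ck^{2/3}$. Integration by parts therefore bounds these terms by $O((|j|k^{1/3})^{-M})$, which proves $(a)$.

In case $(b)$ we have $t,t'\le1/4$, so only central terms occur. The phase is
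\[
R\tau(s-1)+\pi j'\lambda-\kappa S_s(x,\eta)-\kappa'S_s(x',\eta),\qquad j'=j+\tfrac14(\kappa+\kappa')\in\tfrac12\Z .
\]
The $s$-derivatives of all terms but $\pi j'\lambda$ are $O(C_1R)$, while $\lambda\gtrsim C_2R$. So the terms with $j'\ne0$ are $O((|j'|\lambda)^{-M})$. Those with $j'=0$ are the two in the statement.
\end{proof}

\section{Unbalanced improvement: Proof of Theorem \ref{unbalanced}}\label{sec:unb}

\subsection{Two auxiliary estimates}
Let $P_1,\dots,P_n$ be smooth Fourier cutoffs on $\R$, adapted to boundedly overlapping intervals of the same length. For $2\le r\le\infty$ we have
\begin{equation}\label{orth}
\Big(\sum_i\|P_ig\|_r^r\Big)^{\frac1r}\lesssim\|g\|_r,\qquad\Big\|\sum_iP_ig_i\Big\|_r\lesssim n^{1-\frac2r}\Big(\sum_i\|g_i\|_r^r\Big)^{\frac1r}.
\end{equation}
Both are clear for $r=2,\infty$, and follow in general by interpolation.

The second estimate concerns the Fourier multipliers $U_{j,X}=m_{j,X}(hD_Y)$ on $\R$, where $0<h\le1$ and
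\[
m_{j,X}(\omega)=\alpha(X,\omega)e^{i(\Phi(X,\omega)+\pi j/\omega)/h},\qquad X\in Q.
\]
Here $Q$ and $J$ are intervals with $|Q|\lesssim q$ and $|J|\lesssim\ell\le1$, and $\alpha(X,\cdot)$ is supported in $J$. Either $J\subset[1/4,4]$ and $j$ runs over the integers with $|j|\le N$, or $N=1$ and only $j=0$ occurs. In the second case the term $\pi j/\omega$ is absent and $J$ may contain $0$.

\begin{prop}\label{L4}
Let $\Lambda\ge N\ge1$, $\sigma>0$, and $\rho=\min(\sigma,1)$. Suppose that on $Q\times J$
\[
|\partial_\omega^l\alpha|\lesssim\ell^{-l},\qquad|\partial_\omega^{2+l}\Phi|\lesssim\Lambda\ell^{-l},\qquad l\ge0 .
\]
Suppose also that one of the following holds:
\begin{enumerate}
\item[$(i)$] $\alpha$ is smooth and supported in $Q\times J$, and on this set $|\partial_X\partial_\omega^2\Phi|\sim\sigma/q$, $|\partial_X^l\partial_\omega^2\Phi|\lesssim\sigma q^{-l}$, and $|\partial_X^l\alpha|\lesssim q^{-l}$ for $l\ge1$;
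\item[$(ii)$] $\sigma\ell^2\lesssim h$.
\end{enumerate}
Then $\|U_{j,X}\|_{\infty\to\infty}\lesssim1+\ell(\Lambda/h)^{1/2}$, and
\begin{equation}\label{eq:L4}
\Big(\frac1{Nq}\sum_j\int_Q\|U_{j,X}g\|_4^4\,dX\Big)^{\frac14}\lesssim\Big(\frac\Lambda{N\rho}\Big)^{\frac14}\log\Big(2+\frac{\rho\Lambda}h\Big)\|g\|_4 .
\end{equation}
\end{prop}

We postpone the proof to Section \ref{sec:L4}.

\subsection{Reductions}
By \eqref{speed} we may assume that the input and the output are restricted to a $y$-interval of length $O(R^2)$. They are then restricted to a set of measure $O(R^3)$, so kernels of size $O(R^{-10})$ can be discarded. In particular, we may replace $T_R$ by $F(\sqrt L)$. Indeed, the two multipliers differ by $O(R^{-M}(1+s)^{-M})$, and we can use \eqref{symbol} with $|h_m|\le1$.

By symmetry it suffices to treat $\eta>0$ and fixed signs of $x,x'$. We decompose smoothly into the pieces $\eta\sim1/k$, with $k$ dyadic and $1/2\le k<C_2R$, and one \emph{low frequency piece} $0<\eta\le2/(C_2R)$.

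The pieces with $k<R^{\epsilon_0}$ are harmless. Each involves $O(k)$ terms of \eqref{symbol}. The multiplier $\eta\mapsto F(\sqrt{(2m+1)\eta})$ has a kernel with bounded $L^1$ norm. The remaining factor, cut off to $\eta\sim1/k$, has a kernel with $L^1$ norm $O(k^C(1+|x|)^{-2}(1+|x'|)^{-2})$ for an absolute constant $C$. So these pieces contribute $O(R^{C\epsilon_0})$. The right side of \eqref{unb} is $\gtrsim R^{\delta(p)-3c}$, so this is acceptable if $\epsilon_0$ and $c$ are small. It is also acceptable for $p=8/3$.

For the other pieces we use Lemma \ref{rep}. For the low frequency piece we put $k=R$ and $N=1$. Since $\int|F|\,ds\lesssim1/R$, Minkowski's inequality allows us to fix $s$. We change variables by
\[
h=\frac1k,\qquad X=\frac{s|x|}k,\qquad X'=\frac{s|x'|}k,\qquad Y=\frac{s^2y}{k^2},\qquad\omega=\frac{k\eta}{s^2}.
\]
Then $t=\omega X$, $t'=\omega X'$, $\lambda=1/(h\omega)$, and $y\eta=Y\omega/h$. The integrations in $s$ and $x'$ produce the factor $k/R\sim1/N$. We also choose one term of Lemma \ref{hermite} in each factor $W$, with parameters $\nu$ and $\nu'$.

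We are left with operators of the form
\begin{equation}\label{cT}
\cT f(X,\cdot)=\frac{(\nu\nu')^{-\frac14}}N\sum_jc_j\int U^{X'}_{j,X}f(X',\cdot)\,dX',\qquad|c_j|=1,
\end{equation}
where $X$ and $X'$ are restricted by $\one_a$ and $\one_b$. The operator $U^{X'}_{j,X}$ is a multiplier as in Proposition \ref{L4}, with
\[
\Phi(X,\omega)=\frac{\kappa\Theta(\omega X)+\kappa'\Theta(\omega X')+\pi j_0}\omega,\qquad j_0\in\{0,\tfrac12\}.
\]
For the low frequency piece we have instead
\[
\Phi(X,\omega)=-\kappa\int_0^X\sqrt{1-\omega^2v^2}\,dv-\kappa'\int_0^{X'}\sqrt{1-\omega^2v^2}\,dv .
\]
In this case the phase and the amplitude extend smoothly across $\omega=0$, because $1/\lambda=h\omega$. We work with the extension, since the restriction to $\omega>0$ is bounded on $L^p$ for $1<p<\infty$.

\subsection{Estimates for $\cT$}
We set
\[
\mu=\frac ak,\qquad\mu'=\frac bk,\qquad\rho=\max(\mu^3,h),\qquad\ell=\min(\nu,\nu').
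\]
If $\cT\ne0$, then $\mu,\mu'\lesssim1$. Moreover, $\mu\sim1$ unless the output term is central, and likewise for $\mu'$. Note also that $N/h\sim R$, $R\rho\gtrsim1$, and $\ell\gtrsim h^{2/3}$.

\begin{lem}\label{three}
We have
\begin{align*}
\|\cT\|_{2\to2}&\lesssim\ell^{\frac14}(\mu\mu')^{\frac12},\qquad\|\cT\|_{\infty\to\infty}\lesssim\ell^{\frac14}R^{\frac12},\\
\|\cT\|_{4\to4}&\lesssim\ell^{-\frac18}\mu^{\frac14}(\mu')^{\frac34}\rho^{-\frac14}\log(2+R\rho/\ell).
\end{align*}
\end{lem}

\begin{proof}
Write $\cT=\sum_J\cT_J$, using a smooth partition of the $\omega$-range into $O(1/\ell)$ intervals $J$ of length $c\ell$. In $\cT_J$ the variable $X$ lies in an interval $Q$ of length $O(q)$, $q=\nu\mu$, and $X'$ lies in an interval of length $O(\nu'\mu')$. If $c$ is small, $1-\omega X\sim\nu$ on $Q\times J$ for output terms of type $(C)$ or $(O)$. The same holds for the input term. Hence, for fixed $X'$, the first hypothesis of Proposition \ref{L4} holds with $\Lambda=N\ell^{-1/2}$.

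When $\kappa\ne0$, a direct computation gives
\[
|\partial_X\partial_\omega^2\Phi|=X^2(1-\omega^2X^2)^{-\frac32}.
\]
We distinguish four cases according to the output term.
\begin{itemize}
\item Type $(C)$ with $\mu>h^{1/3}$: we majorize $\one_a$ by a smooth cutoff to $X\sim\mu$. Then $(i)$ holds with $\sigma=\mu^3$.
\item Type $(C)$ with $\mu\le h^{1/3}$: $(ii)$ holds with $\sigma=h$.
\item Type $(O)$: $(i)$ holds with $\sigma=\nu^{-1/2}$.
\item Type $(A)$: $(ii)$ holds with $\sigma=1$.
\end{itemize}
In each case $\min(\sigma,1)\sim\rho$. We apply Minkowski's and H\"older's inequalities in $X'$, and H\"older's inequality in $j$. By Plancherel's theorem and Proposition \ref{L4}, for $r=2,4,\infty$,
\begin{equation}\label{TJ}
\|\cT_J\|_{r\to r}\lesssim(\nu\nu')^{-\frac14}(\nu\mu)^{\frac1r}(\nu'\mu')^{1-\frac1r}B_r,
\end{equation}
where $B_2=1$, $B_4=\ell^{-1/8}\rho^{-1/4}\log(2+R\rho/\ell)$, and $B_\infty=\ell^{3/4}R^{1/2}$.

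It remains to sum over $J$. If $\nu<\nu'$, the output term is not central, and the intervals $Q$ for different $J$ have bounded overlap. By the first inequality in \eqref{orth}, $\cT$ then satisfies the bound \eqref{TJ}. If $\nu'\le\nu$, we use both inequalities in \eqref{orth} and lose a factor $\ell^{2/r-1}$. In either case the total power of $\nu$, $\nu'$, and $\ell$ is at most $\ell^{1/4}$, $\ell^{-1/8}$, and $\ell^{1/4}$ for $r=2$, $4$, and $\infty$, respectively.
\end{proof}

\subsection{Completion of the proof}
Let $8/3\le p<3$. Interpolating the $L^2$ and $L^4$ bounds gives
\begin{equation}\label{below3}
\|\cT\|_{p\to p}\lesssim\ell^{\frac3{2p}-\frac12}(\mu')^{1-\frac1p}\Big(\frac{\mu^3}\rho\Big)^{\frac1{3p}}R^{\delta(p)}(R\rho)^{-\delta(p)}\log(2+R\rho/\ell),
\end{equation}
since $\mu^{1/p}\rho^{1/p-1/2}=(\mu^3/\rho)^{1/(3p)}\rho^{-\delta(p)}$. The power of $\ell$ is positive, so we can sum over all terms of Lemma \ref{hermite}. For $p=8/3$, summation over $k$ gives $O(\log^2R)$, which proves the second assertion of Theorem \ref{unbalanced}.

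If $8/3<p<3$, the factor $(R\rho)^{-\delta(p)}$ absorbs the logarithm of $R\rho$. For $3\le p<\infty$ we interpolate \eqref{below3}, taken at the exponent $14/5$, with the $L^\infty$ bound. As $\delta(p)$ is affine in $1/p$ for $p\ge 8/3$ and $\delta(\infty)=1/2$, we obtain for all $8/3<p<\infty$
\[
\|\cT\|_{p\to p}\lesssim\ell^cR^{\delta(p)}\Gamma^c,\qquad\Gamma:=\mu'\,\frac{\mu^3}\rho\,\frac1{R\rho}=\mu'\,\frac kR\min\Big(\frac{a^3}{k^2},\frac{k^2}{a^3}\Big).
\]
Since $\mu'=b/k\lesssim1$ and $k\lesssim R$, we have
\[
\Gamma\lesssim\frac kR,\qquad\Gamma\lesssim\frac bR,\qquad\Gamma\lesssim\frac Rk\min\Big(\frac{a^3}{R^2},\frac{R^2}{a^3}\Big).
\]
Multiplying the square of the first bound by the other two, we get
\[
\Gamma^4\lesssim\frac kR\,\frac bR\min\Big(\frac{a^3}{R^2},\frac{R^2}{a^3}\Big).
\]
Summation over the terms of Lemma \ref{hermite} and over dyadic $k\lesssim R$ yields \eqref{unb}.\qed

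\section{Proof of Proposition \ref{L4}}\label{sec:L4}

Let $\Phi_j=\Phi+\pi j/\omega$ and $\gamma_0=(h/\Lambda)^{1/2}$. We write $\|\cdot\|_{(r)}$ for the $L^r$ norm in $(j,X,Y)$, with the normalization in \eqref{eq:L4}.

\subsection{Kernel estimates}
Let $\gamma_0\le\gamma\lesssim\ell$, and let $\phi_I$ be a bump function adapted to an interval $I$ of length $\sim\gamma$ which meets $J$. Fix $\omega_I\in I\cap J$ and set
\[
w=\gamma\Lambda,\qquad A=\gamma^2\Lambda/h\ge1,\qquad Y_I=Y_I(j,X)=-\partial_\omega\Phi_j(X,\omega_I).
\]
The kernel $k_I$ of $U_{j,X}\phi_I(hD)$ is $O(\gamma/h)$. On $I\cap J$ we have $\partial_\omega\Phi_j=-Y_I+O(w)$. So, if $|Y-Y_I|\ge Cw$, integration by parts gives $|k_I(Y)|\lesssim(\gamma/h)(\gamma|Y-Y_I|/h)^{-3}$. Consequently,
\begin{equation}\label{kernel}
\|k_I\|_1\lesssim A,\qquad\int_{|Y-Y_I|\ge Cw}|k_I(Y)|\,dY\lesssim A^{-2}.
\end{equation}

If $\ell\le\gamma_0$, the same argument with $\gamma=\ell$ and $w=h/\ell$ shows that the kernel of $U_{j,X}$ has bounded $L^1$ norm. Both assertions of the proposition follow in this case. So we assume $\ell>\gamma_0$. Cutting $J$ into $O(\ell/\gamma_0)$ intervals of length $\gamma_0$ and using \eqref{kernel}, we get the $L^\infty$ bound.

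\subsection{Whitney decomposition}
For $\gamma=8^i\gamma_0$, $i\ge0$, take a smooth partition of unity on $\R$ by bumps whose supports have length $2\gamma$. Let $\Pi_\gamma(\omega_1,\omega_2)$ be the sum of the tensor products of those pairs of bumps whose supports are at distance at most $\gamma$. Then $\Pi_\gamma=1$ for $|\omega_1-\omega_2|\le\gamma$, and $\Pi_\gamma=0$ for $|\omega_1-\omega_2|>5\gamma$. Hence $\Pi_\gamma-\Pi_{\gamma/8}=\Pi_\gamma(1-\Pi_{\gamma/8})$. Telescoping, we get on $J\times J$
\[
1=\sum_{\gamma_0\le\gamma\lesssim\ell}\ \sum_{(I,I')}\phi_I(\omega_1)\phi_{I'}(\omega_2).
\]
Here $|I|\sim|I'|\sim\gamma$ and $\dist(I,I')\lesssim\gamma$, and $\dist(I,I')\sim\gamma$ if $\gamma>\gamma_0$. For each $\gamma$ the intervals $I$, the intervals $I'$, and the sums $I+I'$ have bounded overlap.

Let $u=U_{j,X}g$ and $u_I=\phi_I(hD)u$. Let $g_I=\widetilde\phi_I(hD)g$, where $\widetilde\phi_I$ is a bump equal to $1$ on $I$. Plancherel's theorem in $Y$ gives
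\begin{equation}\label{whitney}
\|u\|_{(4)}^2\lesssim\sum_\gamma\Big(\sum_{(I,I')}\|u_Iu_{I'}\|_{(2)}^2\Big)^{\frac12}.
\end{equation}
We claim that, with $E_\gamma=1+\min(1/\sigma,\gamma^2/h)$,
\begin{equation}\label{claim}
\|u_Iu_{I'}\|_{(2)}^2\lesssim\frac\Lambda NE_\gamma\,\|g_I\|_4^2\|g_{I'}\|_4^2 .
\end{equation}
Assuming this, \eqref{whitney} and \eqref{orth} give $\|u\|_{(4)}^2\lesssim(\Lambda/N)^{1/2}\sum_\gamma E_\gamma^{1/2}\|g\|_4^2$. We also have
\[
\sum_\gamma E_\gamma^{\frac12}\lesssim\log\Big(2+\frac\Lambda h\Big)+\rho^{-\frac12}\log\Big(2+\frac\rho h\Big)\lesssim\rho^{-\frac12}\log\Big(2+\frac{\rho\Lambda}h\Big).
\]
So \eqref{eq:L4} follows. For $\gamma=\gamma_0$, \eqref{claim} is immediate from \eqref{kernel}. From now on $\gamma>\gamma_0$.

\subsection{Bilinear $L^2$ estimate}
We first show that
\begin{equation}\label{bilinear}
\big\|U_{j,X}\phi_I(hD)G\cdot U_{j,X}\phi_{I'}(hD)G'\big\|_{(2)}^2\lesssim\frac{E_\gamma}{\gamma N}\|G\|_2^2\|G'\|_2^2 .
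\end{equation}
Majorize the sum over $j$ by a sum with weight $\varrho(j/N)$, where $0\le\varrho\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Take the Fourier transform in $Y$, fix the frequency $\varpi/h$ of the product, and expand the square. By Schur's test, the best constant in \eqref{bilinear} is at most
\[
Ch^{-1}\sup_{\varpi,\omega}\int|\mathcal K(\omega,\widetilde\omega)|\,d\widetilde\omega,
\]
where $\omega,\widetilde\omega\in I\cap J\cap(\varpi-I'\cap J)$ and
\[
\mathcal K=\Big(\frac1q\int_Q\mathcal A(X)e^{i\Psi(X)/h}dX\Big)\Big(\frac1N\sum_j\varrho(j/N)e^{2\pi ijz}\Big).
\]
Here $\mathcal A$ is the product of the four amplitudes, and
\begin{align*}
\Psi(X)&=\int_{\widetilde\omega}^\omega\int_{\varpi-v}^v\partial_\omega^2\Phi(X,v')\,dv'dv,\\
z&=\frac1{2h}\Big(\frac1\omega+\frac1{\varpi-\omega}-\frac1{\widetilde\omega}-\frac1{\varpi-\widetilde\omega}\Big).
\end{align*}

For $v$ between $\omega$ and $\widetilde\omega$, the number $2v-\varpi$ has a fixed sign and size $\sim\gamma$. Under $(i)$ we therefore have $|\Psi'|\sim\sigma\gamma|\omega-\widetilde\omega|/q$ and $|\Psi^{(l)}|\lesssim\sigma\gamma|\omega-\widetilde\omega|q^{-l}$. Integration by parts bounds the first factor of $\mathcal K$ by
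\[
C(1+\sigma\gamma|\omega-\widetilde\omega|/h)^{-2}.
\]
Under $(ii)$ this bound is trivial. The second factor of $\mathcal K$ is $O((1+N\dist(z,\Z))^{-2})$.

As a function of $\widetilde\omega$, $z$ vanishes at $\omega$ and is monotone, with derivative of size $\gamma/h$. Changing variables, we get
\[
\int|\mathcal K|\,d\widetilde\omega\lesssim\frac h\gamma\int_{|z|\lesssim\gamma^2/h}\frac{dz}{(1+\sigma|z|)^2(1+N\dist(z,\Z))^2}\lesssim\frac{hE_\gamma}{\gamma N}.
\]
If only $j=0$ occurs, the second factor is absent, and the first one alone gives the same bound with $N=1$. This proves \eqref{bilinear}.

\subsection{Proof of \eqref{claim}}
For $n\in\Z$ let $\Delta_n=[nw,(n+1)w)$, and let $\Delta_n^*$ be its $C'w$-neighborhood, where $C'$ is a large constant. Set
\[
v_n=U_{j,X}\phi_I(hD)(g_I\one_{\Delta_n^*}),\qquad v_n'=U_{j,X}\phi_{I'}(hD)(g_{I'}\one_{\Delta_n^*}).
\]
For $Y\in Y_I(j,X)+\Delta_n$ write $u_I=v_n+r$ and $u_{I'}=v_n'+r'$. This defines $r$ and $r'$ for all $(j,X,Y)$.

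Since $|Y_I-Y_{I'}|\lesssim w$, only the tails of $k_I$ and $k_{I'}$ contribute to $r$ and $r'$. By \eqref{kernel} and Young's inequality,
\[
\|r\|_{(4)}\lesssim A^{-2}\|g_I\|_4,\qquad\|u_I\|_{(4)}\lesssim A\|g_I\|_4,
\]
and the same holds for $r'$ and $u_{I'}$. So the difference $u_Iu_{I'}-v_nv_n'=ru_{I'}+u_Ir'-rr'$ has norm $O(\|g_I\|_4\|g_{I'}\|_4)$, which is acceptable.

For the main term we use \eqref{bilinear} and H\"older's inequality:
\[
\sum_n\|v_nv_n'\|_{(2)}^2\lesssim\frac{E_\gamma}{\gamma N}\sum_n\|g_I\|_{L^2(\Delta_n^*)}^2\|g_{I'}\|_{L^2(\Delta_n^*)}^2\lesssim\frac{wE_\gamma}{\gamma N}\|g_I\|_4^2\|g_{I'}\|_4^2 .
\]
As $w=\gamma\Lambda$, this proves \eqref{claim}, and hence Proposition \ref{L4}.\qed

\section{Sharpness of the index $\delta(p)$}\label{sec:sharp}

It remains to prove the necessity in case $(ii)$ of Theorem \ref{main}. By duality we may assume $8/3<p<\infty$. Choose $\chi$ so that $\widehat\chi$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Let $F(s)=\psi(s)\chi(R(s-1))$ as before.

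Suppose that $S^\delta$ is bounded on $L^p$. With $G(t)=F(\sqrt t)$ we have the subordination formula
\[
G(L)=c_\delta\int_0^\infty G^{(\delta+1)}(t)\,t^\delta(1-L/t)_+^\delta\,dt,
\]
where $G^{(\delta+1)}$ is the Weyl fractional derivative. It vanishes for $t\ge2$ and has $L^1$ norm $O(R^\delta)$. Hence $\|F(\sqrt L)\|_{p\to p}\lesssim R^\delta$. The next proposition then forces $\delta\ge\delta(p)$, and completes the proof of Theorem \ref{main}.

\begin{prop}
For $2\le p<\infty$ and large $R$, we have $\|F(\sqrt L)\|_{p\to p}\gtrsim R^{\frac12-\frac4{3p}}$.
\end{prop}

\begin{proof}
We use Lemma \ref{rep}$(b)$ with $C_1=1$ and $C_2\ge10$. Let $\beta$ and $\vartheta$ be nonnegative nonzero bump functions, supported in $[1/(2C_2),1/C_2]$ and $[1/4,1/2]$, respectively. Set
\[
f(x,y)=\vartheta(x/R)\int e^{i(y\eta+S_1(x,\eta))}\beta(R\eta)\,d\eta .
\]
In the variables $X=x/R$, $Y=y/R^2$, and $\omega=R\eta$, the phase is
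\[
R\Big(Y\omega+\int_0^X\sqrt{1-\omega^2v^2}\,dv\Big).
\]
Its second derivative in $\omega$ has size $R$. So van der Corput's lemma gives $|f|\lesssim R^{-3/2}$, and integration by parts gives $|f|\lesssim(R|Y|)^{-M}$ for large $|Y|$. Therefore
\begin{equation}\label{fnorm}
\|f\|_p\lesssim R^{-\frac32+\frac3p}.
\end{equation}

For $0<x,x'\le R$ and $R\eta\in\operatorname{supp}\beta$, Lemma \ref{rep}$(b)$ and the last assertion of Lemma \ref{hermite} give
\[
K_F(x,x',\eta)=\frac1\pi\int F(s)\frac{\cos(S_s(x,\eta)-S_s(x',\eta))}{((1-t^2)(1-t'^2))^{1/4}}\,ds+O(R^{-2}).
\]
Let $0<x\le R^{2/3}$, and write $s=1+u/R$ and $x'=RX'$. For bounded $u$, as $R\to\infty$, we have uniformly $t=o(1)$ and
\[
S_s(x,\eta)=S_1(x,\eta)+o(1),\qquad S_s(x',\eta)=S_1(x',\eta)+u\tau+o(1),
\]
where $\tau=\int_0^{X'}(1-\omega^2v^2)^{-1/2}dv\in(0,1)$.

Now we multiply $K_F$ by $\vartheta(X')e^{iS_1(x',\eta)}$, write the cosine as a sum of two exponentials, and integrate in $x'$. One of the two terms oscillates rapidly in $X'$ and contributes $o(1)$. In the other, the integration in $u$ produces $\widehat\chi(\tau)=1$. Hence
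\[
F(\sqrt L)f(x,y)=\int e^{i(y\eta+S_1(x,\eta))}\big(V(R\eta)+o(1)\big)\beta(R\eta)\,d\eta,
\]
where
\[
V(\omega)=\frac1{2\pi}\int\frac{\vartheta(X')}{(1-\omega^2X'^2)^{1/4}}\,dX'\ge c>0 .
\]
If $0<x\le R^{2/3}$ and $|y|\le R$, then $|S_1(x,\eta)-x|\le\eta^2x^3\le1/100$ and $|y\eta|\le1/10$. So there is no cancellation in the integral, and $|F(\sqrt L)f|\gtrsim R^{-1}$ on this rectangle. Thus $\|F(\sqrt L)f\|_p\gtrsim R^{-1+\frac5{3p}}$. Comparing with \eqref{fnorm} proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} L. Carleson and P. Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. 44 (1972).

\bibitem{CO} P. Chen and E. M. Ouhabaz, \emph{Weighted restriction type estimates for Grushin operators and application to spectral multipliers and Bochner--Riesz summability}, Math. Z. 282 (2016).

\bibitem{Fe} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971).

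\bibitem{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).

\bibitem{JLR} E. Jeong, S. Lee, and J. Ryu, \emph{Hermite spectral projection operator}, arXiv preprint, June 2020.

\bibitem{KST} C. Kenig, R. Stanton, and P. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. 46 (1982).

\bibitem{LR} S. Lee and J. Ryu, \emph{Bochner--Riesz means for the Hermite and special Hermite expansions}, Adv. Math. 400 (2022).

\bibitem{MM} A. Martini and D. M\"uller, \emph{A sharp multiplier theorem for Grushin operators in arbitrary dimensions}, Rev. Mat. Iberoam. 30 (2014).

\bibitem{MS} A. Martini and A. Sikora, \emph{Weighted Plancherel estimates and sharp spectral multipliers for the Grushin operators}, Math. Res. Lett. 19 (2012).

\bibitem{Me} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in: Hyperbolic Equations and Related Topics, Academic Press, 1986.

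\bibitem{MNSS} D. M\"uller, L. Niedorf, A. Seeger, and B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

\bibitem{Ni} L. Niedorf, \emph{A $p$-specific spectral multiplier theorem with sharp regularity bound for Grushin operators}, Math. Z. 301 (2022).

\bibitem{Ol} F. W. J. Olver, \emph{Uniform asymptotic expansions for Weber parabolic cylinder functions of large orders}, J. Res. Nat. Bur. Standards 63B (1959).

\bibitem{DL} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge Univ. Press, 2010.

\bibitem{RS} K. M. Rogers and A. Seeger, \emph{Endpoint maximal and smoothing estimates for Schr\"odinger equations}, J. Reine Angew. Math. 640 (2010).

\bibitem{So} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge Univ. Press, 1993.

\bibitem{TVV} T. Tao, A. Vargas, and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).

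\end{thebibliography}

\end{document}
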